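\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\uH}{\overline H}
\newcommand{\lH}{\underline H}
\def\proofof#1{\medbreak\noindent{\bf Proof of #1.} }

\begin{document}
\title{The nonlinear Dirichlet problem\\ and the determinacy of infinite games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a bounded domain $\Omega\subset\R^d$ and $1<p<\infty$. Suppose that $p>d$, or that $\Omega$ is a convex planar domain. We show that shrinking-step-size tug of war with noise has a value, in Borel pure strategies, for every bounded Borel function on $\partial\Omega$. The value is $p$-harmonic and depends on the noise only through $p$. It is thus a canonical solution of the Dirichlet problem for all bounded Borel data, which answers a question of Peres and Sheffield in these cases.

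The proof uses Borel determinacy. Conversely, we show that when $p\ne2$ every infinite game of perfect information can be encoded by a subset of the unit sphere, in such a way that the game is determined if the set is resolutive. It follows that, for each $p\neq2$, Perron's method solves the Dirichlet problem for all analytic subsets of the circle if and only if every real has a sharp. The corresponding statement for Borel sets is a theorem of ZFC that cannot be proved in Zermelo set theory.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded domain in $\R^d$, $d\ge2$, and let $1<p<\infty$. For $p=2$ the Dirichlet problem with discontinuous boundary values is completely understood. By Brelot's theorem, Perron's method solves it for every bounded function $F$ that is measurable for harmonic measure. This includes bounded Borel functions and indicators of analytic sets. The solution is the mean of $F$ at the exit point of Brownian motion; see \cite{Doob}.

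For $p\ne2$ there is no measure to integrate against. Peres and Sheffield \cite{PS} replaced Brownian motion by a game, and the first two of their open questions concern Borel data. Question 6.1, taken from \cite{HKM}, asks whether Perron's method works for such data. Question 6.2 asks whether the game, in any event, assigns them a solution that depends only on $p$. In this paper we answer the second question when $p>d$ and in convex planar domains. We also show that the first, already for indicators of sets, is a form of the determinacy problem for infinite games.

\subsection{Game definition}

We recall the rules from \cite{PS}. A {\bf noise measure} is a compactly supported, mean zero probability measure $\mu$ on $\R^d$, invariant under the orthogonal maps that fix $e_1$. Write $\mu_v$ for its image under a linear similarity taking $e_1$ to $v$; for $v=0$ this is the point mass at $0$. If $(C_{ij})$ is the covariance of $\mu$, put $p(\mu)=(1+C_{11}+C_{22})/C_{22}$. Every $p\in(1,\infty)$ arises in this way.

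In a turn with {\bf step size} $\epsilon$, the winner of a fair coin toss selects $v$ with $|v|\le\epsilon$, and the position moves by $v$ plus a sample from $\mu_v$. Thus it moves at most $\alpha\epsilon$, where $\alpha-1$ is the radius of the smallest closed ball about $0$ that carries $\mu$.

Let $\rho(x)=\dist(x,\partial\Omega)$ and $\Omega_m=\{x\in\Omega:\rho(x)>2^{-m}\}$. In {\bf shrinking-step-size tug of war} the step size is negotiated at the start, whenever $\rho\le\alpha\epsilon$, and at the first exit from each $\Omega_m$, $m\ge1$. One player names an upper bound and the other picks a step size below it, subject to $\alpha\epsilon<\rho$. So either player can make the new step size as small as he likes. Play lasts forever, and produces positions $x_0,x_1,\dots$ in $\Omega$.

Given a bounded $F:\partial\Omega\to\R$, player I receives either the infimum or the supremum of $F$ over the accumulation points of $(x_j)$ on $\partial\Omega$, according to the version of the game. He receives $0$ if there are none. All strategies are pure and Borel measurable in the history.

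Player I {\bf guarantees} $c$ if he has a strategy under which, against any strategy of player II, the payoff dominates a random variable of mean at least $c$. Guarantees for player II are defined symmetrically. The game {\bf has value} $c$ if for every $\eta>0$ player I guarantees $c-\eta$ and player II guarantees $c+\eta$.

\subsection{Main results}

Our positive results hold under either of two hypotheses:
\begin{description}
\item{{\bf (A)}} $p>d$, and $\Omega$ is any bounded domain;
\item{{\bf (B)}} $d=2$, $1<p<\infty$, and $\Omega$ is bounded and convex.
\end{description}

\begin{theorem}\label{value}
Assume {\rm(A)} or {\rm(B)}. For every bounded Borel $F:\partial\Omega\to\R$ there is a $p$-harmonic function $h_F$ on $\Omega$ with the following property. For every noise measure with $p(\mu)=p$ and every $x\in\Omega$, shrinking-step-size tug of war started at $x$ has value $h_F(x)$. This holds for both versions of the payoff, and whichever player names the bound on the step size.
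\end{theorem}

The map $F\mapsto h_F$ is therefore monotone and commutes with affine changes of $F$. By Proposition \ref{games} below, it agrees with the Perron solution whenever the latter exists.

For $A\subset\{0,1\}^{\mathbb N}$, consider the game in which players I and II alternately choose the digits of a sequence, with I moving first, and I wins if the sequence lies in $A$. The set $A$ is {\bf determined} if one of the players has a winning strategy. A set $E\subset\partial\Omega$ is {\bf resolutive} if the upper and lower Perron solutions of $1_E$ agree.

\begin{theorem}\label{strength}
Let $\Gamma$ be the class of Borel sets, or one of the projective classes $\boldsymbol\Sigma^1_n$.
\begin{description}
\item{{\bf (i)}} Let $d\ge2$ and $p\ne2$, and let $\Omega$ be the unit ball. If every subset of $\partial\Omega$ in $\Gamma$ is resolutive, then every set in $\Gamma$ is determined.
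\item{{\bf (ii)}} Conversely, assume {\rm(A)} or {\rm(B)}. If every set in $\Gamma$ is determined, then every subset of $\partial\Omega$ in $\Gamma$ is resolutive.
\end{description}
\end{theorem}

The class $\boldsymbol\Sigma^1_1$ consists of the analytic sets, that is, the continuous images of Borel sets. Combining Theorem \ref{strength} with the results quoted in Proposition \ref{logic} gives the following.

\begin{cor}\label{indep}
Let $p\ne2$, and let $\Omega$ be the unit disc.
\begin{description}
\item{{\bf (i)}} Every analytic subset of the circle is resolutive if and only if every real has a sharp. In particular this statement is true if there is a measurable cardinal, and false in G\"odel's constructible universe.
\item{{\bf (ii)}} The statement that every Borel subset of the circle is resolutive is provable in {\rm ZFC}. It is not provable in Zermelo set theory with choice.
\end{description}
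The negative assertions hold for the unit ball in every dimension $d\ge2$.
\end{cor}

For the last part of (ii), note that the proof of Theorem \ref{strength}(i) uses only classical analysis, and so can be carried out in Zermelo set theory with choice.

We do not prove Theorem \ref{value} when $d\ge3$ and $p\le d$. The only missing ingredient is the locality estimate of Lemma \ref{local}. Nor do we claim that $h_F$ is a Perron solution for every Borel {\em function} $F$.

\subsection{Motivation and earlier work}

Continuous functions are resolutive, as are bounded semicontinuous functions on regular domains \cite[Chapter 9]{HKM}. Resolutivity is also known for quasicontinuous Sobolev data and for various perturbations on small sets; see \cite{AM,Kurki,BBS,Kim,BBSj}. Recent work with discontinuous data, such as \cite{PW}, still rests on the semicontinuous case. Corollary \ref{indep} gives one reason for this slow progress: no argument confined to the usual spaces of analysis can reach all Borel sets.

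Section 5 of \cite{PS} obtains a value for Borel data by allowing finitely additive strategies, using \cite{MS}, and leaves open whether that value depends on $\mu$. Our proof of Theorem \ref{value} uses the auxiliary game from Martin's proof of Blackwell determinacy \cite{Martin98}. The way we extract compact sets in Theorem \ref{strength}(ii) also comes from that paper. What must be added is an estimate showing that either player can make the position converge at almost no cost, however rough the data. Since the equation is nonlinear, it is not enough to know that long excursions can be made unlikely.

Theorem \ref{strength}(i) starts from the failure of the mean value property found by Wolff \cite{Wolff} and Lewis \cite{LewisW}. From it, Llorente, Manfredi and Wu \cite{LMW} deduced that the line is a finite union of sets of $p$-harmonic measure zero, by combining many separated frequencies. We use the same idea, and then reduce the number of small sets to three. With three sets the $p$-Laplacian takes a majority vote: either player can force the outcome into any two of them. The reduction is an approximate version of the fact that a self-dual monotone Boolean function, other than a dictatorship, generates the majority function; see \cite{Monjardet}. A majority vote in which one option is an immediate win for a given player amounts to a move by that player. Votes at successive scales can therefore simulate any infinite game.

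\subsection{More definitions and background}

The {\bf lower Perron solution} $\lH_F$ is the supremum of the $p$-subharmonic functions $v$ on $\Omega$ that are bounded above and satisfy $\limsup_{x\to\xi}v(x)\le F(\xi)$ for all $\xi\in\partial\Omega$. The {\bf upper Perron solution} is $\uH_F=-\lH_{-F}$. We have $\lH_F\le\uH_F$, and we write $\lH_E$ for $\lH_{1_E}$. Thus $E$ is resolutive exactly when $\lH_E+\lH_{\partial\Omega\setminus E}=1$.

We use the following standard facts without comment; see \cite{HKM,Lindqvist}.
\begin{itemize}
\item The comparison principle and the strong maximum principle hold.
\item A $p$-harmonic function $u$ on an open set $D$ is $C^1$, and $|\nabla u|\le C\sup|u|/\dist(\cdot,\partial D)$. Locally uniform limits of $p$-harmonic functions are $p$-harmonic.
\item If $D$ is bounded and satisfies an exterior ball condition, continuous boundary values are attained. The modulus of continuity near a boundary point depends only on the radius of the balls, a bound for $u$, and the modulus of the data near that point.
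\item Under (A) or (B) the domain $\Omega$ is regular, so compact subsets of $\partial\Omega$ are resolutive \cite[Proposition 9.31]{HKM}.
\end{itemize}
With $V(\xi)=|\xi|^{p-2}\xi$ and $W=|\xi|+|\xi'|$, we also have
\begin{equation}\label{mono}
\begin{split}
(V(\xi)-V(\xi'))\cdot(\xi-\xi')&\ge cW^{p-2}|\xi-\xi'|^2,\\
|V(\xi)-V(\xi')|&\le CW^{p-2}|\xi-\xi'|.
\end{split}
\end{equation}
The deeper results we need are collected in three propositions.

\begin{prop}\label{pde}
\begin{description}
\item{{\bf (i)}} {\rm\cite{LewisF}} If $p>d$ and $D\ne\R^d$ is open, then
$$\int|\phi|^p\dist(\cdot,\partial D)^{-p}\le C(p,d)\int|\nabla\phi|^p$$
for Lipschitz $\phi$ with compact support in $D$.
\item{{\bf (ii)}} {\rm\cite{Manfredi}} If $u\le v$ are $p$-harmonic in a planar domain and agree at one point, then $u\equiv v$.
\item{{\bf (iii)}} {\rm\cite{Wolff,LewisW}} If $p\ne2$, there is a Lipschitz $p$-harmonic function $\Phi(t,h)$ on the half plane $h>0$, of period one in $t$, such that $\Phi\to0$ as $h\to\infty$ but $\int_0^1\Phi(t,0)\,dt\ne0$.
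\end{description}
\end{prop}

\begin{prop}\label{games}
\begin{description}
\item{{\bf (i)}} {\rm\cite[Proposition 1.1, Theorem 1.2]{PS}} Let $G$ be a smooth bounded domain, and let $f\in C(\overline G)$ be $p$-harmonic in $G$. Play with a fixed step size $\epsilon$. When the position comes within $\alpha\epsilon$ of $\partial G$, the game ends at a boundary point within $\alpha\epsilon$ of it, and the payoff is the value of $f$ there. Infinite plays pay $0$. Then the supremum of what player I can guarantee tends to $f$ uniformly as $\epsilon\to0$.
\item{{\bf (ii)}} {\rm\cite[Theorem 4.2]{PS}} The value of shrinking-step-size tug of war, when it exists, lies between $\lH_F$ and $\uH_F$.
\end{description}
\end{prop}

\begin{prop}\label{logic}
Borel sets are determined {\rm\cite{Martin75}}, but this cannot be proved in Zermelo set theory with choice {\rm\cite{Friedman}}. Analytic sets are all determined if and only if every real has a sharp {\rm\cite{Martin70,Harrington}}. This holds if there is a measurable cardinal, and fails in the constructible universe.
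\end{prop}

For the classes $\Gamma$ above, determinacy with binary moves is equivalent to determinacy with countably many moves at each turn. See \cite{Kanamori} for this and for background on sharps.

\section{Values for Borel data}\label{valuesection}

\subsection{Locality}

The point of the next lemma is that $L$ does not depend on the modulus of continuity of the common boundary values.

\begin{lemma}\label{local}
For every $\delta>0$ there is $L=L(\delta,p,d)\ge2$ with the following property. Let $D\ne\R^d$ be open, and assume that $p>d$, or that $d=2$ and $D$ is convex. Let $x\in D$ and $r\ge L\dist(x,\partial D)$. Suppose that $u,v:\overline D\cap B(x,r)\to[0,1]$ are continuous, $p$-harmonic in $D\cap B(x,r)$, and equal on $\partial D\cap B(x,r)$. Then $|u(x)-v(x)|\le\delta$.
\end{lemma}

\begin{proof}
Take $x=0$. Write $\rho_D=\dist(\cdot,\partial D)$ and $W=|\nabla u|+|\nabla v|$. By symmetry it is enough to bound $u-v$ from above.

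\smallskip
{\em The case $p>d$.} Here $p>2$. Scale so that $r=2$. Then $\rho_D\le2$ and $W\le C/\rho_D$ on $D\cap B(0,1)$. Let $\zeta$ be a cutoff supported in $B(0,1)$ with $\zeta(0)=1$. Put $w=(u-v-\delta/2)_+$, extended by zero outside $D$. Then $w\zeta$ is Lipschitz with compact support in $D$.

Choose $k\ge1$ so large that, with $N=k+p-1$, the number $\theta=(k+1)/N<1$ satisfies $p\theta\ge p-2$. Then choose $q\ge p$ with $q-2\ge q\theta$. Test the difference of the two equations with $w^k\zeta^q$. By (\ref{mono}), the Cauchy--Schwarz inequality and $|\nabla w|\le W$,
$$
\int|\nabla w|^pw^{k-1}\zeta^q\le\int W^{p-2}|\nabla w|^2w^{k-1}\zeta^q
\le C\int\rho_D^{2-p}w^{k+1}\zeta^{q-2}.
$$
Let $\phi=w^{N/p}\zeta^{q/p}$ and $J=\int|\nabla\phi|^p<\infty$. By the choice of $k$ and $q$, the last integrand is at most $C(\phi^p\rho_D^{-p})^\theta$. H\"older's inequality and Proposition \ref{pde}(i) now give $J\le C(J^\theta+1)$, so $J\le C(p,d)$.

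The function $\phi$ vanishes at a point within $2/L$ of the origin. By Morrey's inequality, $w(0)^{N/p}\le CL^{d/p-1}$. Hence $w(0)\le\delta/2$ when $L$ is large.

\smallskip
{\em The case $d=2$, $p\le2$, $D$ convex.} Let $M(L)$ be the supremum of $u(x)-v(x)$ over all configurations allowed in the statement. It decreases to a limit $M$, and we suppose that $M>0$. Take configurations $(D_j,u_j,v_j,r_j)$ with $\rho_{D_j}(0)=1$, $r_j\to\infty$ and $u_j(0)-v_j(0)\to M$.

Along a subsequence, the functions $\dist(\cdot,\R^2\setminus D_j)$ converge locally uniformly to $\dist(\cdot,\R^2\setminus D)$ for a convex open set $D$. We may also assume that $u_j\to u$ and $v_j\to v$ locally uniformly in $D$. Recentering the configurations at any point of $D$ shows that $u-v\le M$. Equality holds at $0$, so $u-v\equiv M$ by Proposition \ref{pde}(ii).

Let $w_j=(u_j-v_j-M/2)_+$, and let $e_j=W_j^{p-2}|\nabla w_j|^2$, with $e_j=0$ where $W_j=0$. Take a cutoff $\zeta$ supported in $B(0,3)$ and equal to $1$ on $B(0,2)$. Since $p\le2$ and $|\nabla w_j|\le W_j$, we have $W_j^{p-2}|\nabla w_j|\le e_j^{(p-1)/p}$. Testing with $w_j\zeta^p$ and using H\"older's inequality therefore gives $\int e_j\zeta^p\le C$. As $W_j\le C/\rho_{D_j}$ on the support of $\zeta$, it follows that
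$$\int\rho_{D_j}^{2-p}|\nabla(w_j\zeta)|^2\le C.$$

In a convex domain $\rho_D$ is concave, so $\operatorname{div}(\rho_D^{1-p}\nabla\rho_D)\le(1-p)\rho_D^{-p}$. Integrating against $\phi^2$ yields
$$\int\rho_D^{-p}\phi^2\le\frac4{(p-1)^2}\int\rho_D^{2-p}|\nabla\phi|^2$$
for compactly supported Lipschitz $\phi$. Apply this in $D_j$ to $w_j\zeta$, and use Fatou's lemma. We obtain $M^2\int_{D\cap B(0,2)}\rho_D^{-p}<\infty$. This is false, because $p>1$ and $\partial D$ has positive length in $B(0,2)$.
\end{proof}

\subsection{One stage of the game}

The rules treat the players symmetrically, so the next lemma applies to either of them.

\begin{lemma}\label{stage}
Let $D$ be a bounded open set satisfying a uniform exterior ball condition. Let $u:\R^d\to[0,1]$ be uniformly continuous and $p$-harmonic in $D$, and let $\delta>0$. There are $\epsilon_0>0$ and a strategy, jointly Borel in the starting point $x\in D$, the fixed step size $\epsilon\le\epsilon_0$ and the history, with the following property. Against any opposing strategy, the exit time $\tau$ of $D$ satisfies
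$$\E[u(x_\tau);\,\tau<\infty]\ge u(x)-\delta.$$
\end{lemma}

\begin{proof}
First let $G$ be a smooth bounded open set, let $f:\R^d\to[0,1]$ be uniformly continuous and $p$-harmonic in $G$, and let $\theta>0$. We claim that for $x\in G$ and small $\epsilon$ there are a jointly Borel strategy and a stopping time $\sigma$ such that
\begin{equation}\label{copy}
\begin{gathered}
\dist(x_k,G)\le\theta\ \text{ for }k\le\sigma,\qquad
\dist(x_\sigma,\partial G)\le\theta\ \text{ if }\sigma<\infty,\\
\E[f(x_\sigma);\,\sigma<\infty]\ge f(x)-\theta.
\end{gathered}
\end{equation}
For each single pair $(x,\epsilon)$ this follows from Proposition \ref{games}(i), with $\theta/2$ in place of $\theta$ and with a bound on $\epsilon$ that does not depend on $x$.

To make the strategy Borel, divide the pairs $(x,\epsilon)$ into countably many Borel cells, each with a representative $(x^*,\epsilon^*)$. Take the cells so small that $|x-x^*|$ and $|\epsilon^*/\epsilon-1|$ are uniformly small. The process
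$$x^*_k=x^*+(\epsilon^*/\epsilon)(x_k-x)$$
is a play of the game with step size $\epsilon^*$ started at $x^*$. It stays uniformly close to $x_k$ while it is in $G$. Using for it the strategy and stopping time of the representative proves (\ref{copy}).

Now choose $s$ smaller than the radius of the exterior balls, and so small that $u$ varies by at most $\delta/2$ over distances $5s$. Let $\theta$ be much smaller than $s$. Choose a smooth open set $G$ with
$$\{\dist(\cdot,D^c)\ge3\theta\}\subset G\subset\{\dist(\cdot,D^c)>2\theta\}.$$
If $x\in G$, apply (\ref{copy}) with $f=u$. Without leaving $D$, and at an expected cost of at most $\theta$, the position reaches a point $y$ within $4\theta$ of $\partial D$. If $x\notin G$, put $y=x$.

From a fixed finite family, select a ball $B(z,s)\subset D^c$ with $|y-z|\le s+5\theta$. Apply (\ref{copy}) in the annulus $s-2\theta<|\cdot-z|<2s$, taking for $f$ the radial $p$-harmonic function that equals $1$ on the inner ball and $0$ outside the outer one. Its Lipschitz constant is at most $C/s$. So with probability at least $1-C\theta/s$ the position enters $B(z,s)$ before it leaves $B(z,3s)$. On that event $\tau<\infty$ and $|x_\tau-y|\le5s$. The total loss is at most $\theta+\delta/2+C\theta/s$, which is less than $\delta$ for small $\theta$.
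\end{proof}

\subsection{Plans on a tree}

For the rest of Section \ref{valuesection}, assume (A) or (B), and let $0\le F\le1$. Fix a small $\eta>0$, and put $\delta_k=2^{-k}\eta$ and $r_k=2^{-k}$ for $k\ge1$. Choose integers $1/\eta\le m_1<m_2<\cdots$ such that $\Omega_{m_1}\ne\emptyset$ and
\begin{equation}\label{levels}
L(\delta_k)\,2^{-m_k}\le r_k/2.
\end{equation}
Next choose $s_k<2^{-m_k-1}$ so small that every $p$-harmonic function from a ball $B(y,2^{-m_k-1})$ to $[0,1]$ oscillates by at most $\delta_k$ on $B(y,s_k)$.

Take a finite set $N_k\subset\partial\Omega_{m_k}$ and continuous functions $\chi_y\ge0$, $y\in N_k$, with $\chi_y$ supported in $B(y,s_k)$. We require $\sum_y\chi_y\le1$ everywhere, with equality on $\partial\Omega_{m_k}$. For $\phi:N_k\to[0,1]$ write $\hat\phi=\sum_y\phi(y)\chi_y$. Let $H_k\phi$ be the $p$-harmonic function on $\Omega_{m_k}$ with boundary values $\hat\phi$. It exists because each $\Omega_m$ has exterior balls of radius $2^{-m}$.

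The operators $H_k$ are monotone and do not increase uniform distances. Moreover $H_k1=1$ and $H_k(1-\phi)=1-H_k\phi$. None of these objects involves $\mu$.

A {\bf node} is a finite sequence $t=(y_1,\dots,y_k)$ with $y_i\in N_i$, and a {\bf branch} is an infinite one. Define a function $f$ on branches by $f=F(\lim y_k)$ if the limit exists, and $f=0$ otherwise. A {\bf plan} for $f$ is a function $M$ from nodes to $[0,1]$ such that
\begin{align}
H_{k+1}[M(t,\cdot)](y_k)&\ge M(t)-\delta_k &&\text{for every node }t=(y_1,\dots,y_k),\label{plan1}\\
\liminf_k M(y_1,\dots,y_k)&\le f &&\text{on every branch.}\label{plan2}
\end{align}
Plans for $1-f$ are defined in the same way. The next lemma adapts the argument of \cite{Martin98}.

\begin{lemma}\label{plans}
Suppose that $F$ is Borel, or that $F=1_E$ with $E\in\Gamma$ and all sets in $\Gamma$ are determined. Then there are $c:N_1\to[0,1]$, a plan $M$ for $f$ and a plan $M'$ for $1-f$ such that $M\ge c-\eta$ and $M'\ge1-c-\eta$ on $N_1$.
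\end{lemma}

\begin{proof}
The conditions for different first entries do not interact, so fix $y_1\in N_1$. Given $c_1\in(0,1]$, consider the following game of perfect information.

At the node $(y_1,\dots,y_k)$ there is a current claim $c_k>0$. Alice plays a rational-valued $\phi:N_{k+1}\to[0,1]$ with $H_{k+1}\phi(y_k)\ge c_k$. Bob picks $y_{k+1}$ with $\phi(y_{k+1})>0$, and the new claim is $c_{k+1}=\phi(y_{k+1})$. Both players always have a legal move. Alice wins if $\liminf c_k\le f$.

There are countably many moves at each turn. If $F$ is Borel, Alice's winning set is Borel. If $F=1_E$, it is the union of the Borel set $\{\liminf c_k=0\}$ and the set $\{\lim y_k\text{ exists and lies in }E\}$, so it belongs to $\Gamma$. In both cases the game is determined.

If Alice has a winning strategy, let $M$ be the claim it produces at each node, and let $M=0$ at nodes that Bob cannot reach. This is a plan for $f$ with $M(y_1)=c_1$.

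Suppose that Bob has a winning strategy. We construct a plan $M'$ for $1-f$ with $M'(y_1)=1-c_1$. To some nodes we attach positions consistent with his strategy, and there we put $M'=1-c_k$. At all other nodes $M'=0$. Given the position attached to $t=(y_1,\dots,y_k)$, let
$$\psi(y)=\inf\{\phi(y):\phi\text{ is legal and Bob answers it with }y\},$$
where $\inf\emptyset=1$.

We claim that $H_{k+1}\psi(y_k)\le c_k$. Otherwise there is a legal $\phi$ close to $\psi$ that satisfies $\phi(y)<\psi(y)$ whenever $\phi(y)>0$. Bob's answer to this $\phi$ contradicts the definition of $\psi$.

For each $y$ with $\psi(y)<1$, choose a legal $\phi$ that Bob answers with $y$ and that satisfies $\phi(y)\le\psi(y)+\delta_k$. Attach the resulting position to $(t,y)$. Then $M'(t,\cdot)\ge1-\psi-\delta_k$, which gives (\ref{plan1}). Along any branch, either $M'$ is eventually $0$ or the attached positions form a play won by Bob. In the second case $\liminf c_k>f$. So (\ref{plan2}) holds for $1-f$.

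Finally, let $c(y_1)$ be the supremum of $M(y_1)$ over all plans for $f$, and note that $0$ is a plan. If $c(y_1)+\eta\le1$, Bob wins the game with $c_1=c(y_1)+\eta$, and we obtain $M'$. Otherwise take $M'=0$ on the nodes that begin with $y_1$.
\end{proof}

\subsection{Carrying out a plan}

\begin{lemma}\label{carry}
Let $M$ satisfy {\rm(\ref{plan1})}, and let $x\in\Omega_{m_1}$. Either player has a strategy in the shrinking-step-size game from $x$ such that, against any opposing strategy, there are random variables $Z_k\in[0,1]$, adapted to a filtration $(\mathcal F_k)$, with the following properties.
\begin{description}
\item{{\bf (i)}} $\E Z_1\ge H_1M(x)-\eta$ and $\E[Z_{k+1}\mid\mathcal F_k]\ge Z_k-4\delta_k$.
\item{{\bf (ii)}} If $Z_k=0$ then $Z_{k+1}=0$. If all $Z_k$ are positive, there is a branch with $Z_k=M(y_1,\dots,y_k)$ and $|y_{k+1}-y_k|\le2r_k$ for all $k$, and the game positions converge to $\lim y_k$.
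\end{description}
\end{lemma}

\begin{proof}
The player works in stages. Stage $k\ge1$ begins at the first exit from $\Omega_{m_k}$, and $\mathcal F_k$ is the history up to that time. He then holds a node $t=(y_1,\dots,y_k)$, the position lies in $B(y_k,s_k)$, and $Z_k=M(t)>0$. If he gives up, or if a stage never ends, all later $Z_j$ are $0$.

Put $\phi=M(t,\cdot)$, $B=B(y_k,r_k)$ and $U=\Omega_{m_{k+1}}\cap B$. Let $g=\zeta\hat\phi$, where $\zeta$ is a continuous cutoff supported in $B$ and equal to $1$ on $B(y_k,r_k/2)$. Let $u$ be $p$-harmonic in $U$ and equal to $g$ outside $U$.

The functions $u$ and $H_{k+1}\phi$ agree on $\partial\Omega_{m_{k+1}}\cap B(y_k,r_k/2)$. Also $y_k$ is within $2^{-m_k}$ of $\partial\Omega_{m_{k+1}}$, and this domain is convex in case (B). By (\ref{levels}), Lemma \ref{local} and (\ref{plan1}),
$$u(y_k)\ge H_{k+1}\phi(y_k)-\delta_k\ge Z_k-2\delta_k.$$
Since $B(y_k,2^{-m_k-1})\subset U$, the value of $u$ at the current position is at least $Z_k-3\delta_k$.

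The player now applies Lemma \ref{stage} to $u$ successively in the sets $\Omega_j\cap B$, $m_k<j\le m_{k+1}$, with errors that sum to $\delta_k$. Each application begins at the first exit from $\Omega_{j-1}$, when the step size is negotiated. He caps it by the $\epsilon_0$ of that lemma, and also requires $\alpha\epsilon<2^{-j-1}$. Then no negotiation occurs before the exit from $\Omega_j$, and the exit point lies in $\Omega_{j+1}$. If the position leaves $B$, then $u=0$ there and he gives up.

Let $x'$ be the exit point from $U$, and interpret $g(x')$ as $0$ if there is none. We have shown that $\E[g(x')\mid\mathcal F_k]\ge Z_k-4\delta_k$. If $g(x')=0$ he gives up. Otherwise $x'\in B\setminus\Omega_{m_{k+1}}$, and he takes the first $y_{k+1}\in N_{k+1}$, in a fixed order, with
$$\chi_{y_{k+1}}(x')>0\quad\text{and}\quad\phi(y_{k+1})\ge g(x').$$
Then $Z_{k+1}=\phi(y_{k+1})\ge g(x')$ and $|y_{k+1}-y_k|\le r_k+s_{k+1}\le2r_k$.

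The initial stage is the same, with $\phi=M|_{N_1}$, $B=\R^d$, $\zeta=1$ and total error $\eta$. It starts with the least $j\ge1$ such that $x\in\Omega_j$. If all stages are completed, the positions during stage $k$ lie in $B(y_k,r_k)$, so they converge to $\lim y_k$.
\end{proof}

\proofof{Theorem \ref{value}}
After an affine change we may assume that $0\le F\le1$ and that all possible payoffs lie in $[0,1]$. Take $c,M,M'$ from Lemma \ref{plans}, and put $h_\eta=H_1c$. This function is $p$-harmonic in $\Omega_{m_1}$ and does not depend on $\mu$.

Let player I carry out $M$. By Lemma \ref{carry}(i), $Z_k+4\sum_{j<k}\delta_j$ is a bounded submartingale. Hence $Z_k$ converges almost surely to a limit with $\E Z_\infty\ge h_\eta(x)-6\eta$. When $Z_\infty>0$, the positions converge to a point $\xi\in\partial\Omega$, and $F(\xi)\ge Z_\infty$ by (\ref{plan2}). So in every version of the game player I guarantees $h_\eta(x)-6\eta$. By carrying out $M'$, player II guarantees $h_\eta(x)+6\eta$.

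Playing these strategies against each other for two values $\eta,\eta'$ shows that $|h_\eta-h_{\eta'}|\le6(\eta+\eta')$ wherever both are defined. Thus $h_\eta$ converges locally uniformly in $\Omega$ as $\eta\to0$. The limit $h_F$ is $p$-harmonic, is independent of $\mu$, and is the value of the game. \qed

\proofof{Theorem \ref{strength}(ii)}
Let $F=1_E$ with $E\in\Gamma$, and take $c,M,M'$ and $h_\eta$ as above. Consider the branches along which $M\ge\eta$ and $|y_{k+1}-y_k|\le2r_k$ for all $k$. They form a compact set of branches, on which $y_k$ converges uniformly. So their limits form a compact set $K$, and $K\subset E$ by (\ref{plan2}).

Let player I carry out $M$, and stop $Z_k$ when it first falls below $\eta$. The stopped process still satisfies Lemma \ref{carry}(i). Hence, with probability at least $h_\eta(x)-7\eta$, it is never stopped, and the positions converge to a point of $K$. By Theorem \ref{value}, Proposition \ref{games}(ii) and the resolutivity of $K$,
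$$\lH_E(x)\ge\lH_K(x)=\uH_K(x)\ge h_\eta(x)-7\eta.$$
The same argument with $M'$ gives $\lH_{\partial\Omega\setminus E}(x)\ge1-h_\eta(x)-7\eta$. Add the two inequalities and let $\eta\to0$. \qed

\section{Games encoded in the boundary}

This section does not use tug of war or hypotheses (A) and (B).

\subsection{Periodic boundary values}

Let $\T=\R/\mathbb Z$ and $\HH=\{y\in\R^d:y_d>0\}$.

\begin{lemma}\label{periodic}
For each $f\in C(\T)$ there is a unique bounded $p$-harmonic function $u_f$ on $\HH$ with boundary values $f(y_1)$. It depends only on $(y_1,y_d)$, and there is a number $\cE(f)$ such that
\begin{equation}\label{rate}
|u_f(y)-\cE(f)|\le C\max|f|/y_d.
\end{equation}
The functional $\cE$ is monotone and invariant under shifts of $\T$. It satisfies $\cE(af+b)=a\cE(f)+b$ for all $a,b\in\R$.
\end{lemma}

\begin{proof}
Let $K\ge\max|f|$. Let $U_R$ be the $p$-harmonic function on $\HH\cap B(0,R)$ with boundary values
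\begin{equation}\label{barrier}
\max\{f(y_1),\,K-R+|y|\}.
\end{equation}
These equal $K$ on the round part of the boundary. As $R\to\infty$, the functions $U_R$ decrease to the largest solution bounded by $K$. The smallest is constructed in the same way. Both inherit the symmetries of the data, so both are functions of $(y_1,y_d)\in\T\times(0,\infty)$.

Now let $u,v$ be bounded solutions on this cylinder, with $u\le v$ on its boundary, and let $w=(u-v-\delta)_+$ with $\delta>0$. Test the difference of the equations with $w$ times a cutoff that falls from $1$ to $0$ between heights $R$ and $2R$. The gradients are $O(1/y_d)$, so the cutoff contributes $O(R^{1-p})$. By (\ref{mono}), $w$ is constant, and hence zero. This proves uniqueness and monotonicity.

Comparison with constants shows that the range of $u_f$ at height $h$ shrinks as $h$ increases. By the gradient bound its length is at most $C\max|f|/h$. This gives (\ref{rate}). The other properties follow from uniqueness.
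\end{proof}

In particular $|\cE(f)-\cE(g)|\le\max|f-g|$. For $\Psi\in C(\T^N)$, let $\cE^N(\Psi)$ be the result of applying $\cE$ in the last variable, then in the preceding one, and so on. For $g\in C(\T)$, Lemma \ref{periodic} gives
\begin{equation}\label{sumprod}
\cE^N\Bigl(\sum_ig(t_i)\Bigr)=N\cE(g),\qquad \cE^N\Bigl(\prod_ig(t_i)\Bigr)=\cE(g)^N.
\end{equation}

\begin{lemma}\label{compose}
Given finitely many $\Psi_j\in C(\T^N)$ and $\delta>0$, there are positive integers $\lambda_1,\dots,\lambda_N$ such that the functions $f_j(t)=\Psi_j(\lambda_1t,\dots,\lambda_Nt)$ satisfy $|\cE(f_j)-\cE^N(\Psi_j)|\le\delta$.
\end{lemma}

\begin{proof}
Let $\Psi\in C(\T^2)$, $\overline\Psi(s)=\cE(\Psi(s,\cdot))$ and $f_\lambda(t)=\Psi(t,\lambda t)$. We show that $\cE(f_\lambda)\to\cE(\overline\Psi)$ as the integer $\lambda$ tends to infinity.

Consider a sequence along which $s_\lambda\to s$ and $\lambda s_\lambda\to t_0$ in $\T$. The functions $u_{f_\lambda}(s_\lambda+y_1/\lambda,\,y_d/\lambda)$ have equicontinuous boundary values that converge locally uniformly to $\Psi(s,t_0+y_1)$. By uniqueness they converge to the solution with those values. Therefore (\ref{rate}) gives, for each $L$,
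$$\limsup_{\lambda\to\infty}\ \max_s|u_{f_\lambda}(s,L/\lambda)-\overline\Psi(s)|\le C\max|\Psi|/L.$$
Since $\cE(f_\lambda)=\cE(u_{f_\lambda}(\cdot,L/\lambda))$ and $L$ is arbitrary, the claim follows.

The functionals involved are $1$-Lipschitz, so the convergence is uniform over compact families of $\Psi$. We may thus substitute $t_N=\lambda t_{N-1}$ with arbitrarily small error, treating $t_1,\dots,t_{N-2}$ as parameters. Repeat until one variable remains.
\end{proof}

\subsection{Three small sets}

From now on $p\ne2$. We use three {\bf colors}, called $0$, $1$ and $*$.

\begin{prop}\label{three}
For every $\delta>0$ there are disjoint closed sets $C_0,C_1,C_*\subset\T$ and continuous functions $g_0,g_1,g_*:\T\to[0,1]$ such that $\cE(g_i)\le\delta$, and $g_i=1$ outside $C_j\cup C_k$ whenever $i,j,k$ are the three colors.
\end{prop}

\begin{proof}
Call an integer $\kappa$ {\em good} if for every $\delta>0$ there are continuous $f_1,\dots,f_\kappa:\T\to[0,1]$ with $\max_jf_j\equiv1$ and $\cE(f_j)\le\delta$. By Lemma \ref{compose} and truncation, it is enough to find nonnegative continuous functions on some $\T^N$ whose maximum is at least $1$ and for which $\cE^N$ is small.

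\smallskip
{\em Some $\kappa$ is good.} By Proposition \ref{pde}(iii), after a change of sign if necessary, there is $\phi\in C(\T)$ with $\cE(\phi)=0$ and $\int\phi=2b>0$. Choose $\kappa$ so that $\kappa^{-1}\sum_{j=1}^\kappa\phi(t+j/\kappa)\ge b$ for all $t$. For $\theta>0$, define on $\T^N$
$$\Psi_j=e^{-\theta bN}\prod_{i=1}^Ne^{\theta\phi(t_i+j/\kappa)},\qquad1\le j\le\kappa.$$
The product of the $\Psi_j$ is at least $1$, and hence so is their maximum. For $\theta\le1$ we have $e^{\theta\phi}\le1+\theta\phi+C\theta^2$, so $\cE(e^{\theta\phi})\le e^{C\theta^2}$. By (\ref{sumprod}) and shift invariance, $\cE^N(\Psi_j)\le e^{N(C\theta^2-\theta b)}$. For small $\theta$ this tends to zero as $N\to\infty$.

\smallskip
{\em If $\kappa\ge4$ is good, so is $\kappa-1$.} Given $\delta$, choose $N$ with $(3/4)^N\le\delta$. Take $f_1,\dots,f_\kappa$ as in the definition, with $\cE(f_j)\le\delta/(3N)$, and put $g=\max(f_1,f_2)$.

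If $\cE(g)\le1/2$, use the $\kappa-1$ functions
$$\prod_ig(t_i)\qquad\text{and}\qquad\sum_if_j(t_i),\quad3\le j\le\kappa.$$
Their maximum is at least $1$, because $g(t_i)<1$ forces $f_j(t_i)=1$ for some $j\ge3$.

If $\cE(g)>1/2$, put $g'=\min(1,\frac32(1-g))$. Then $\cE(g')\le\frac32(1-\cE(g))\le3/4$. Use the three functions
$$\prod_ig'(t_i),\qquad3\sum_if_1(t_i),\qquad3\sum_if_2(t_i),$$
together with $\kappa-4$ zero functions. Their maximum is at least $1$, because $g'(t_i)<1$ forces $g(t_i)>1/3$.

In both cases (\ref{sumprod}) shows that $\cE^N\le\delta$ for each function. We conclude that $3$ is good.

\smallskip
{\em Separating the colors.} Take three functions $f_i$, indexed by the colors, with $\max_if_i\equiv1$ and $\cE(f_i)\le\delta/4$. Cut $\T$ at a finite nonempty set $\Sigma$ into arcs, and give each arc a color $i$ such that $f_i\ge1/2$ on it. For $r>0$, let $C_i$ consist of the points of arcs of color $i$ at distance at least $r$ from $\Sigma$. Put
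$$g_i=\min\bigl(1,\ \max(2f_i,\ 2-\dist(\cdot,\Sigma)/r)\bigr).$$
These have all the required properties, except perhaps $\cE(g_i)\le\delta$. Let $f=\min(1,2f_i)$, so that $\cE(f)\le\delta/2$. It remains to show that $\cE(g_i)\to\cE(f)$ as $r\to0$.

Work in the half plane. As $r\downarrow0$, the functions $u_{g_i}$ decrease to a bounded $p$-harmonic function $u\ge u_f$, with boundary values $f$ off $\Sigma$. Suppose that $\ell=\limsup_{y\to b}u(y)>f(b)$ at some $b\in\Sigma$. Choose $y^n\to b$ with $u(y^n)\to\ell$, and consider the functions $u(b+|y^n-b|\,y)$. A subsequence converges locally uniformly on the closed half plane minus the origin.

The limit is $p$-harmonic, is at most $\ell$, and has boundary values $f(b)$ off the origin. It takes the value $\ell$ at a point of the unit semicircle, and that point must be interior. This contradicts the strong maximum principle. Hence $u$ has boundary values $f$ everywhere, and $u=u_f$. Now (\ref{rate}) gives $\cE(g_i)\to\cE(f)$.
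\end{proof}

The number three is optimal: if $\max(f_1,f_2)\equiv1$ with $f_1,f_2\ge0$, then $\cE(f_1)+\cE(f_2)\ge1$.

\subsection{A majority vote in the ball}

Let $\Omega$ be the unit ball, so that $\rho(x)=1-|x|$, and fix a unit vector $e$. We regard the sets $C_i$ as periodic subsets of $\R$.

\begin{lemma}\label{vote}
Let $\delta>0$, and let $C_0,C_1,C_*$ be as in Proposition \ref{three}. There are $L$ and $R$ such that the following holds for all sufficiently large $\lambda$. Let $v\le1$ be $p$-subharmonic in $\Omega$, and let $0<s\le\lambda^{-2}$. Suppose that
$$\rho(a)=L/\lambda,\qquad|a\cdot e|\le1/2,\qquad v(a)\ge5\delta.$$
Then for at least two colors $i$ there is a point $a'$ with
$$\rho(a')=s,\qquad|a'-a|\le R/\lambda,\qquad\lambda\,a'\cdot e\in C_i,\qquad v(a')>v(a)-5\delta.$$
\end{lemma}

\begin{proof}
By (\ref{rate}), choose $L$ so that $u_{g_i}\le2\delta$ at heights at least $L/2$, for all three colors. Let $U^i$ be the function $U_{R_0}$ with boundary values (\ref{barrier}), where $f=g_i$ and $K=1$. By Dini's theorem we can choose $R_0>L+1$ so that
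\begin{equation}\label{small}
U^i(t,0,\dots,0,h)\le3\delta\qquad\text{for }0\le t\le1,\quad L/2\le h\le L.
\end{equation}
Put $R=3R_0$.

Suppose that two colors fail, and let $i$ be the third. With $c=v(a)-5\delta\ge0$, we then have
\begin{equation}\label{fail}
v(x)\le c+g_i(\lambda\,x\cdot e)\qquad\text{whenever }\rho(x)=s\text{ and }|x-a|\le R/\lambda.
\end{equation}
Indeed, $v\le c$ where $\lambda x\cdot e$ has one of the failing colors, and $g_i=1$ elsewhere.

Let $b=a/|a|$ and $\beta=(1-(b\cdot e)^2)^{1/2}$. For large $\lambda$ we have $4/5\le\beta\le1$. On the tangent plane $\{x\cdot b=1\}$, the function $\lambda x\cdot e$ has gradient of length $\lambda\beta$. So there is a similarity $x\mapsto y$ of ratio $\lambda\beta$ such that:
\begin{itemize}
\item $y_d=\lambda\beta(1-x\cdot b)$;
\item $y_1=\lambda x\cdot e$ modulo $1$ on the tangent plane;
\item $b$ goes to $(t,0,\dots,0)$ for some $t\in[0,1)$.
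\end{itemize}
It maps $\Omega$ into $\HH$, and $a$ to $(t,0,\dots,0,\beta L)$. At every point of $\Omega$, the numbers $y_1$ and $\lambda x\cdot e$ differ by at most $y_d$ modulo $1$.

Let $G=\{x:\rho(x)>s,\ |y|<R_0\}$, where $x$ ranges over $\Omega$. This set contains $a$, and its closure lies in $\Omega$ and within $R/\lambda$ of both $a$ and $b$. On the part of $\partial G$ where $|y|=R_0$ we have $U^i=1\ge v$. On the rest of $\partial G$ we have $\rho=s$, so
$$y_d\le\lambda\bigl(s+\tfrac12|x-b|^2\bigr)\le(1+R^2)/\lambda.$$
Both $U^i$ and $g_i$ are uniformly continuous, and $U^i\ge g_i$ on the flat boundary. So for large $\lambda$ we have $U^i(y)\ge g_i(\lambda x\cdot e)-\delta$ at these points.

By (\ref{fail}), $v\le c+\delta+U^i$ on all of $\partial G$. The comparison principle and (\ref{small}) give $v(a)\le c+4\delta$. This contradicts the definition of $c$.
\end{proof}

\subsection{From resolutivity to winning strategies}

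\proofof{Theorem \ref{strength}(i)}
For $k\ge1$, apply Proposition \ref{three} and Lemma \ref{vote} with $\delta=2^{-k}/100$. This gives sets $C^k_i$ and constants $L_k,R_k$. Choose $\gamma_k>0$ so that the closed $\gamma_k$-neighborhoods of $C^k_0,C^k_1,C^k_*$ are disjoint. Then choose $\lambda_k$ large enough for Lemma \ref{vote}, and growing so fast that $L_1/\lambda_1<1$ and
\begin{equation}\label{scales}
\frac{L_{k+1}}{\lambda_{k+1}}\le\frac1{\lambda_k^2},\qquad
\sum_{j>k}\frac{R_j}{\lambda_j}\le\frac{\gamma_k}{\lambda_k},\qquad
\sum_{j\ge1}\frac{R_j}{\lambda_j}\le\frac12.
\end{equation}

Say that $\xi\in\partial\Omega$ has {\bf code} $(i_1,i_2,\dots)$ if $\dist(\lambda_k\xi\cdot e,\,C^k_{i_k})\le\gamma_k$ for all $k$. A point has at most one code. The points that have a code form a compact set, on which the code is a continuous function.

Given $A\subset\{0,1\}^{\mathbb N}$, let $E$ be the set of coded points for which one of the following holds:
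\begin{itemize}
\item the code contains no star and belongs to $A$;
\item the first star of the code is in an odd place.
\end{itemize}
Odd places are those at which player I moves. The set $E$ is the union of a continuous preimage of $A$ and a Borel set, so $E\in\Gamma$ if $A\in\Gamma$. We show that $A$ is determined if $E$ is resolutive.

Fix $a^1$ with $a^1\cdot e=0$ and $\rho(a^1)=L_1/\lambda_1$. If $E$ is resolutive, then one of $\lH_E(a^1)$ and $\lH_{\partial\Omega\setminus E}(a^1)$ is at least $1/2$. Suppose that it is the first. Then there is a $p$-subharmonic $v\le1$ with $v(a^1)>1/4$ and $\limsup_{x\to\xi}v(x)\le0$ for every $\xi\in\partial\Omega\setminus E$.

We build chains $a^1,a^2,\dots$ as follows. Given $a^k$, apply Lemma \ref{vote} with $\lambda=\lambda_k$ and $s=L_{k+1}/\lambda_{k+1}$. Call a color {\em available} at $a^k$ if it has a point $a'$ as in the lemma. Choose an available color $i_k$, and take such a point as $a^{k+1}$.

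By (\ref{scales}), $|a^k\cdot e|\le1/2$ throughout. The total loss in $v$ is at most $1/20$, so $v(a^k)>1/5$ throughout. Hence the lemma applies at every step, and at least two colors are always available. By (\ref{scales}) again, every infinite chain converges to a boundary point $\xi$ with code $(i_k)$. Since $\limsup_{x\to\xi}v(x)\ge1/5$, we have $\xi\in E$.

Here is a strategy for player I. He maintains a chain whose colors are the digits played so far. At his own turn, at least one available color is a digit, and he plays it.

At a turn of player II, the color $*$ is not available. For otherwise we could choose it and continue the chain forever, obtaining a point of $E$ whose first star is in an even place. So both digits are available, and player I can extend the chain whichever one is played.

The resulting infinite chain converges to a point of $E$ whose code is the play. So the play belongs to $A$, and the strategy is winning.

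If instead $\lH_{\partial\Omega\setminus E}(a^1)\ge1/2$, the same construction gives chains that converge to coded points outside $E$. Along a chain of digits, the color $*$ is now unavailable in odd places. So player II can follow every move of player I, and can play an available digit at his own turns. The play is the code of a point outside $E$, and hence does not belong to $A$. Thus player II has a winning strategy. \qed

\section{Open questions}

Hypotheses (A) and (B) enter the proof of Theorem \ref{value} only through Lemma \ref{local}. Its planar proof rests on the strong comparison principle, which is not known for $p\ne2$ in higher dimensions.

\begin{question}
Does Lemma \ref{local} hold for convex $D$ when $d\ge3$ and $p\le d$?
\end{question}

An affirmative answer would extend Theorems \ref{value} and \ref{strength}(ii) to all bounded convex domains and all $p$.

Our proof of Theorem \ref{strength}(i) extracts a winning strategy from a single subsolution. A strategy in tug of war gives only almost sure information, which may say nothing about any individual boundary point.

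\begin{question}
Let $p\ne2$, and suppose that shrinking-step-size tug of war in the disc has a value for the indicator of every analytic set. Must every analytic set be determined?
\end{question}

Finally, Brelot's solution is characterized by its behavior under bounded pointwise limits of the data.

\begin{question}
Is there a similarly short analytic characterization of the map $F\mapsto h_F$?
\end{question}

\end{document}
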